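# The inverse function theorem without tame estimates for hyperbolic and Schrödinger systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** Nash–Moser theorems require the linearized operators to be invertible and their inverses to satisfy tame estimates. We prove that the second requirement is superfluous for Cauchy problems whose nonlinearity has order one. One low norm estimate for the linearized problems, with an arbitrary finite loss of derivatives, implies tame estimates in all higher norms. The nonlinear problem is then well posed with the same loss. This applies to all smooth fully nonlinear first order systems, and to Schrödinger and other dispersive systems with analytic first order nonlinearities. For systems in Kovalevskaya form no estimate is needed: the $C^\infty$ Cauchy problem is locally solvable as soon as its linearizations are well posed. An example shows that these statements fail at order two.

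*MSC2020:* 47J07, 58C15, 35L45, 35L60, 35Q55.

## 1. Introduction

A Nash–Moser theorem solves an equation $\Phi(u)=g$ under two hypotheses on the linearized operators. They must have inverses $\Psi(u)$ for all $u$ in a neighbourhood, and these must satisfy tame estimates
$$\|\Psi(u)g\|_s\le C_s\big(\|g\|_{s+r}+(1+\|u\|_{s+\ell})\|g\|_{\ell}\big)\tag{1.1}$$
for large $s$. The conclusions have been sharpened considerably. Texier and Zumbrun [TZ] and Ekeland and Séré [ES] enlarged the set of admissible data. Baldi and Haus [BH2], using [BH1], obtained larger data together with a nonlinear loss of derivatives equal to the linear one. The common test case of these papers is the Schrödinger system with first order nonlinearity of Métivier and Rauch [MR].

All these results take (1.1) as an input. In applications its proof is usually the main task, and it is carried out anew for each equation. For abstract maps it cannot be omitted, by a counterexample of Łojasiewicz and Zehnder [LZ].

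We show that it can be omitted for Cauchy problems
$$\partial_tu=Au+\mathcal N(u)+f,\qquad u(0)=v,\tag{1.2}$$
where $A$ has constant coefficients and any order, and $\mathcal N$ has order one. We assume no symmetrizer, no condition on the multiplicities of characteristics, and no Levi or transparency condition.

Theorem 3.2 says that the classical inverse function theorem holds in $C^\infty$ for (1.2): if the linearized problems are well posed, continuously in $u$, then the data depend diffeomorphically on the solution. Theorem 3.3 gives (1.1) and shows that the nonlinear problem loses no more derivatives than the one linear estimate we start from. Theorem 3.4 removes even the continuity assumption for differential systems in Kovalevskaya form.

For these classes this proves the *linearization principle*, stated as a guideline by Kreiss and Lorenz [KL, Chapter 1]: a nonlinear problem is well posed if its linearizations at all nearby functions are. Theorem 3.5 shows that the principle is false in $C^\infty$ for equations of order two.

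Section 2 explains the idea and Section 3 states the results. The central argument is in Section 5, and the theorems are proved in Sections 6–8.

## 2. Why one estimate is enough: an informal explanation

Let $L=\partial_t-A-K(t)$, with $K$ of order one, satisfy an $L^2$ estimate with a loss of $r$ derivatives. If $r=0$, higher estimates follow by differentiating the equation. If $r>0$ this fails, because an estimate for $s$ derivatives of the solution requires $s+r$ derivatives of the solution itself. Such an estimate can even be destroyed by a perturbation of order zero.

Instead we show that a wave of frequency $\mu$ stays at frequencies $O(\mu)$, up to negligible errors. The $L^2$ estimate then applies to each dyadic piece, and this gives all Sobolev norms at once.

Truncate the coefficients at frequency $\theta=\mu^\delta$, with $\delta$ small. To control high frequencies, use the weights $e^{\pm\xi_j/\theta}$, which translate the coefficients by an imaginary amount $1/\theta$. In time $\tau$, an arbitrary first order operator amplifies frequency $\mu$ by at most $e^{C\mu\tau}$, while our operators amplify it polynomially. The translated operator lies in a holomorphic family, at distance $1/\theta$ from a real segment of good operators. The logarithm of the amplification is subharmonic, so for the translated operator it is at most $C\mu\tau/\theta$. Comparison with the weight shows that the frequency grows by at most $C\mu\tau$, as required.

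## 3. Main results

Let $X=\mathbb R^d$ or $\mathbb T^d$. Let $H^s=H^s(X;\mathbb R^N)$, with norm $\|\cdot\|_s$, and $H^\infty=\bigcap_s H^s$. Complex systems are regarded as real ones. Fix $T>0$ and put
$$\mathcal E=C^\infty([0,T];H^\infty),\qquad \|u\|_{k,s}=\max_{j\le k}\ \sup_{t}\|\partial_t^ju(t)\|_s .$$

**Assumption 3.1.** One of the following holds.

**(H)** $A=0$ and $\mathcal N(u)=F(t,x,u,\nabla u)$. Here $F$ is $C^\infty$, and all its derivatives are bounded when $(u,\nabla u)$ ranges in a bounded set. If $X=\mathbb R^d$, also $F(t,x,0,0)=0$.

**(S)** $A$ is a real Fourier multiplier whose matrix symbol has polynomial growth and satisfies $A(\xi)+A(\xi)^*\le0$. For some integer $\sigma\ge0$, $\mathcal N$ is a real analytic map from a translation invariant open set $\Omega\subset H^{\sigma+1}$ into $H^\sigma$, and it commutes with translations.

Class (S) contains the Schrödinger systems of [MR, TZ, ES, BH2] when their coefficients are analytic. It also contains nonlocal equations, such as the incompressible Euler equations.

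Let $\mathcal O=\mathcal E$ in case (H). In case (S), let $\mathcal O$ be the set of $u\in\mathcal E$ with values in $\Omega$. Define
$$\Phi:\mathcal O\to\mathcal E\times H^\infty,\qquad \Phi(u)=\big(\partial_tu-Au-\mathcal N(u),\,u(0)\big),\qquad L_u=\partial_t-A-\mathcal N'(u).$$

A linear operator $L$ is *well posed on $[0,T]$* if, for every $0<T'\le T$, the problem $Lh=f$, $h(0)=h_0$ has exactly one solution in $C^\infty([0,T'];H^\infty)$ for each $f$ in that space and each $h_0\in H^\infty$. For $g=(f,h_0)$ we write $\|g\|_s=\|h_0\|_s+\int_0^T\|f\|_s\,dt$.

The low norm estimate, at level $p\ge0$ and with loss $r\ge0$, is
$$\|h(t)\|_p\le C_0\Big(\|h(0)\|_{p+r}+\int_0^t\|Lh\|_{p+r}\,dt'\Big)\qquad\text{for all }h\in\mathcal E,\ t\in[0,T].\tag{E}$$

**Theorem 3.2 (Inverse function theorem).** *Let Assumption 3.1 hold, and let $U\subset\mathcal O$ be open. The following are equivalent.*

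*(i) $L_u$ is well posed on $[0,T]$ for every $u\in U$, and the solution $h\in\mathcal E$ depends continuously on $(u,f,h_0)$.*

*(ii) Every point of $U$ has a neighbourhood on which $L_u$ satisfies (E) with fixed $p,r,C_0$.*

*(iii) Every point of $U$ has a neighbourhood on which, for some $C,q$,*
$$\|u(t)-u'(t)\|_0\le C\Big(\|v-v'\|_q+\int_0^t\|f-f'\|_q\,dt'\Big),\qquad t\in[0,T],$$
*where $(f,v)=\Phi(u)$ and $(f',v')=\Phi(u')$.*

*(iv) $\Phi$ is a $C^\infty$ diffeomorphism of $U$ onto an open subset of $\mathcal E\times H^\infty$. Its inverse is causal: data which agree up to time $t$ give solutions which agree up to time $t$.*

There is no smallness condition on $U$ or $T$.

**Theorem 3.3.** *Let Assumption 3.1 hold. Suppose that $L_u$ satisfies (E), with fixed $p,r,C_0$, for all $u$ near $u_*\in\mathcal O$. Let $\Phi(u_*)=(f_*,v_*)$.*

*(i) (Tame estimates) There are $\ell$ and a neighbourhood of $u_*$ on which the solution of $\Phi'(u)h=g$ satisfies, for all $s>p$,*
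$$\|h\|_{0,s}\le C_s\big(\|g\|_{s+r}+(1+\|u\|_{0,s+\ell})\|g\|_\ell\big).$$

*(ii) (No additional loss) There are $s_1$ and $\delta>0$ with the following property. If $s\ge s_1$, $w\in H^{s+r}$ and $\|w\|_{s_1}\le\delta$, then (1.2) with data $(f_*,v_*+w)$ has a solution $u\in C([0,T];H^s)$, and*
$$\|u-u_*\|_{0,s}\le C_s\|w\|_{s+r}.$$

Next consider a system of any order $m$ in Kovalevskaya form,
$$\mathcal P(u):=\partial_t^mu-F\big(t,x,(\partial_t^j\partial_x^\alpha u)_{j+|\alpha|\le m,\ j<m}\big)=0,\qquad \partial_t^ju(0)=v_j\in H^\infty\quad(j<m),\tag{3.1}$$
with $F$ as in (H). A *formal solution* is a function $u\in\mathcal E$ with these Cauchy data such that $\mathcal P(u)$ vanishes to infinite order at $t=0$. Well-posedness of $\mathcal P'(u)$ is defined as above, with $m$ Cauchy data.

**Theorem 3.4 (Linearization principle).** *Suppose that for each formal solution $u$ there is $T_u>0$ such that $\mathcal P'(u)$ is well posed on $[0,T_u]$. Then (3.1) has a solution in $C^\infty([0,T'];H^\infty)$ for some $T'>0$. Any two such solutions agree near $t=0$.*

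For example, let a linear system $P$ of order $m$ in Kovalevskaya form be well posed for every choice of lower order terms. Then every smooth semilinear problem $Pu=G(t,x,(\partial_{t,x}^\beta u)_{|\beta|<m})$ of the form (3.1) is locally solvable. No description of such systems $P$ is needed.

**Theorem 3.5 (Failure at order two).** *There are smooth functions $a(t,x)$, $b(t,y)$, $c(t)$, with $\operatorname{Re}a$, $\operatorname{Re}b$ and $c$ nonnegative, such that the equation*
$$\partial_tu=a\,\partial_y^2u+b\,\partial_x^2u+c\,u^2,\qquad u:[0,1]\times\mathbb T^2\to\mathbb C,\tag{3.2}$$
*has the following properties.*

*(i) Its linearizations satisfy (i) and (ii) of Theorem 3.2 on $U=\mathcal E$, with $p=r=0$.*

*(ii) For every $\delta>0$ and every $T'\in(0,1]$, there is no $C^\infty$ solution on $[0,T']\times\mathbb T^2$ with $u(0)=\delta e^{iy}$.*

Thus a polynomial differential operator can have an invertible derivative at every point of $C^\infty$, with continuous family of inverses, and fail to be locally surjective.

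**Remark 3.6 (Comparison with previous results).** For $r=0$, the passage from linear to nonlinear estimates is the classical energy method; see [IT]. For $r>0$, the results we know either assume higher order estimates [Ha, AL, TZ, BH1, ES] or derive them from a particular structure. The closest of the second kind are those of Iwasaki [Iw] on effectively hyperbolic equations, D'Ancona and Di Flaviano [DD] on degenerate hyperbolic equations, and Lannes [La] on water waves.

In the converse direction, Wakabayashi [W2] and Métivier [Me] showed that nonlinear stability forces hyperbolicity. Theorem 3.2 gives a condition that is necessary and sufficient for Lipschitz stability.

We do not treat boundaries, and we do not know whether analyticity can be dropped in (S).

**Remark 3.7 (Borrowed ideas).** In case (H), the use of complex translations and the eigenvalue bound (5.6) come from the Gevrey theory of Bronshtein [Br]; see Colombini, Nishitani and Rauch [CNR, Proposition 3.1]. Wakabayashi used that theory to locate the singularities of solutions of linear problems; see [W1] and its references. Gaining regularity from an invariance, as in Lemma 4.2, goes back to Ebin and Marsden [EM]. Adding one dyadic piece of the datum at a time is an idea of Hörmander [Hö], used in [BH1, BH2]. Theorem 3.5 realizes the mechanism of [LZ] in a differential equation, on accumulating time intervals as in Colombini and Spagnolo [CS].

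## 4. Functional setting

We complexify spaces and operators when needed. Let $\mathcal B_\mu$ be the space of $L^2$ functions with spectrum in the cube $Q_\mu=[-\mu,\mu]^d$, and let $\Pi_\mu$ be the orthogonal projection onto it. Let $\mathcal E^k=C^k([0,T];H^\infty)$, graded by the norms $\|\cdot\|_{k,s}$ with $k$ fixed.

**Operators of order one.** Put $\mathcal T_zh=h(\cdot+z)$. Let $\mathcal K$ be the space of operators $K\in\mathcal L(H^1,L^2)$ such that $z\mapsto K^z=\mathcal T_zK\mathcal T_{-z}$ is smooth on $\mathbb R^d$ in operator norm. Its derivatives $K^{(\alpha)}$ at $z=0$ are the iterated commutators with $\partial_1,\dots,\partial_d$. Set
$$|K|_l=\max_{|\alpha|\le l}\|K^{(\alpha)}\|_{H^1\to L^2}.$$
By Leibniz' rule, $\|Kh\|_l\le C_l|K|_l\|h\|_{l+1}$. If $K$ depends on time, $|K|_l$ includes the supremum in $t$.

We say that $K$ has *width* $\theta$ if it maps $\mathcal B_\nu$ into $\mathcal B_{\nu+\theta}$ for all $\nu$. Fix a Schwartz function $\varphi$ on $\mathbb R^d$, with integral $1$, whose Fourier transform is supported in $Q_1$ and constant near $0$. For $\theta\ge1$ and $z\in\mathbb C^d$ define
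$$K_\theta^z=\int_{\mathbb R^d}\theta^d\varphi(\theta(z'-z))\,K^{z'}\,dz',\qquad K_\theta=K^0_\theta .$$
This is entire in $z$, and equals $\mathcal T_zK_\theta\mathcal T_{-z}$ for real $z$.

**Lemma 4.1.** *The operator $K_\theta^z$ has width $\theta$. For $|\operatorname{Im}z|\le1/\theta$ and $|\zeta|\le1/\theta$,*
$$|K_\theta^z|_l\le C|K|_l,\qquad |K-K_\theta|_l\le C\theta^{-n}|K|_{l+n},\tag{4.1}$$
$$\Big|K_\theta^{\zeta e_j}-\sum_{k<n}\frac{\zeta^k}{k!}K^{(ke_j)}\Big|_l\le C\theta^{-n}|K|_{l+n}.\tag{4.2}$$
*If $K$ is a differential operator, so is $K^z_\theta$, and the same bounds hold for the $W^{l,\infty}$ norms of the coefficients.*

*Proof.* Let $h\in\mathcal B_\nu$, and let $g$ have compact spectrum disjoint from $Q_{\nu+\theta}$. The spectrum of $z'\mapsto\langle K\mathcal T_{-z'}h,\mathcal T_{-z'}g\rangle$ lies in the difference of the two spectra, so it avoids $Q_\theta$. Hence $\langle K^z_\theta h,g\rangle=0$.

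The functions $\varphi(\cdot-iy)$, $|y|\le1$, are bounded in $L^1$. This gives the first bound in (4.1). The second follows from Taylor's formula, since the moments of $\varphi$ of positive order vanish. For (4.2), expand $K_\theta^{\zeta e_j}$ to order $n$. Apply the first bound to the remainder, and the second, with $n-k$ in place of $n$, to the $k$-th term. The proof for coefficients is the same. ∎

**Lemma 4.2.** *Let $u_*\in\mathcal O$. There are $\ell_0$ and $\delta_0>0$ such that, on the set $\|u-u_*\|_{0,\ell_0}<\delta_0$, the map $\mathcal N$ is smooth tame from each $\mathcal E^k$ to itself, $\mathcal N'(u)\in C([0,T];\mathcal K)$, and*
$$|\mathcal N'(u)|_l\le C_l(1+\|u\|_{0,l+\ell_0}),\qquad \|\mathcal N''(u)[w,w]\|_l\le C_l(\|u\|_{0,l+\ell_0})\,\|w\|^2_{l+\ell_0}.\tag{4.3}$$
*In case (S), $\mathcal N'(u)$ extends holomorphically to complex $u$ in that set, with the same bounds.*

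*Proof.* In case (H) these are the usual Moser estimates.

In case (S), $\mathcal N$ extends holomorphically to a uniform complex neighbourhood of the compact set $u_*([0,T])\subset H^{\sigma+1}$, on which each derivative $\mathcal N^{(i)}$ is bounded. Differentiate $\mathcal T_z\mathcal N(u)=\mathcal N(\mathcal T_zu)$ at $z=0$. This writes $\partial^\alpha\mathcal N(u)$ as a sum of terms
$$\mathcal N^{(i)}(u)[\partial^{\alpha_1}u,\dots,\partial^{\alpha_i}u],\qquad \alpha_1+\dots+\alpha_i=\alpha .$$
By interpolation, their $H^\sigma$ norms are at most $C\|u\|_{\sigma+1+|\alpha|}$. The same argument applies to $(u,w_1,\dots,w_i)\mapsto\mathcal N^{(i)}(u)[w_1,\dots,w_i]$, and hence to time derivatives. This proves tameness and the second bound.

For $K=\mathcal N'(u)$ we have $K^z=\mathcal N'(\mathcal T_zu)$. In the same way,
$$\|K^{(\alpha)}\|_{H^{\sigma+1}\to H^\sigma}\le C(1+\|u\|_{\sigma+1+|\alpha|}).$$
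Write $h=\sum_{|\beta|\le\sigma}\partial^\beta h_\beta$ with $\|h_\beta\|_{\sigma+1}\le C\|h\|_1$, and commute $K$ with $\partial^\beta$. This gives $\|K\|_{H^1\to L^2}\le C\max_{|\beta|\le\sigma}\|K^{(\beta)}\|_{H^{\sigma+1}\to H^\sigma}$, and the statements on $\mathcal N'(u)$ follow. ∎

**Time derivatives.** Write $\|f\|_{k,k;t}$ for the norm taken over $[0,t]$. Given $f\in\mathcal E$, $t\le T$ and $\varepsilon>0$, there is $\tilde f\in\mathcal E$ with
$$\tilde f=f\ \text{ on }[0,t],\qquad \|\tilde f\|_{k,k}\le C_{k,T}\|f\|_{k,k;t}+\varepsilon.\tag{4.4}$$
Indeed, to the right of $t$, keep the Taylor polynomial of degree $k$ of $f$ at $t$, and cut off the remainder in a sufficiently short interval.

**Lemma 4.3.** *Suppose that $L_u$ is well posed on $[0,T]$ and that*
$$\|h\|_{0,0}\le C\big(\|h(0)\|_k+\|L_uh\|_{k,k}\big),\qquad h\in\mathcal E.\tag{4.5}$$
*Then $L_u$ satisfies (E) with $p=0$. If (4.5) is locally uniform in $u$, so is (E).*

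*Proof.* We may assume $k\ge\ell_0$. Replace $L_uh$ by an extension (4.4), solve the resulting problem, and use uniqueness on $[0,t]$. This gives
$$\|h(t)\|_0\le C\big(\|h(0)\|_k+\|L_uh\|_{k,k;t}\big).\tag{4.6}$$
Write $L_u=\partial_t-P$, with $P$ of order $m_0$. Put $I=\int_0^t$, $f=L_uh$ and $h_1=\sum_{l=0}^kI(PI)^lf$. Then $h_1(0)=0$ and $L_u(h-h_1)=(PI)^{k+1}f$. The operator $PI$ maps $L^1H^{s+m_0}$ to $C^0H^s$, and $C^jH^{s+m_0}$ to $C^{j+1}H^s$. Applying (4.6) to $h-h_1$ gives (E) with $r=k+(k+1)m_0$. ∎

After doubling $C_0$, (E) holds for complex functions. By mollification it holds for $h$ that are Lipschitz in time with values in every $H^s$. It also holds with any initial time $t_0$ in place of $0$: multiply $h$ by a cutoff rising from $0$ to $1$ on $[t_0,t_0+\eta]$, and let $\eta\to0$. We use these extensions freely.

## 5. Analysis of the linearized problem

Let $L=\partial_t-A-K(t)$, with $K\in C([0,T];\mathcal K)$, satisfy (E). Fix an integer $q\ge p+r$ and put
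$$n=4N(2q+3).$$
Assume $|K|_{q+n}\le B$ and one of the following.

**(H′)** $A=0$ and $K=\sum_{l=1}^da_l\partial_l+a_0$. The coefficients belong to $C([0,T];W^{k,\infty})$ for all $k$. Their $W^{n,\infty}$ norms and their Lipschitz constants in $t$ are at most $B$.

**(S′)** $A$ is as in (S). For each $j\le d$ there is a family $K_j(\zeta)\in C([0,T];\mathcal K)$, holomorphic near the disc $|\zeta|\le\rho$, such that on this disc:

- $|K_j(\zeta)|_{q+n}\le B$;
- $\partial_\zeta^kK_j(0)=K^{(ke_j)}$ for $k<n$;
- $\partial_t-A-K_j(\zeta)$ satisfies (E), with the same constants, when $\zeta$ is real.

**Proposition 5.1.** *For each $g=(f,h_0)\in\mathcal E^0\times H^\infty$, the problem $Lh=f$, $h(0)=h_0$ has a unique solution $h\in\mathcal E^1$. For all $s>p$,*
$$\|h\|_{0,s}\le C_s\big(\|g\|_{s+r}+|K|_{\lfloor s+r\rfloor+1}\|g\|_{q+2}\big).\tag{5.1}$$
*The constant $C_s$ depends only on $s,d,N,T,p,r,q,C_0,B,\rho$.*

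In particular $C_s$ does not depend on $A$, which may contain a singular parameter. Throughout this section, constants and the meaning of "$\mu$ large" depend only on $d,N,T,p,r,q,C_0,B,\rho$.

**Truncated propagators.** For large $\mu$ and $t_0\in[0,T)$ put
$$\theta=\mu^{1/(4N)},\qquad \tau=\theta^2/\mu,\qquad J=[t_0,t_0+\tau]\cap[0,T].$$
Thus $\theta^n=\mu^{2q+3}$ and $\theta^4\le\mu$. Let $\chi=\chi_0(D/\mu)$, where $\chi_0$ is smooth, $0\le\chi_0\le1$, $\chi_0=1$ on $Q_2$, and $\chi_0=0$ outside $Q_3$.

Let $G\in C([0,T];\mathcal K)$ have width $\theta$, with $|G|_0\le C$. The equation
$$\partial_th=Ah+G(t)\chi h,\qquad h(t_0)=h_0\in\mathcal B_\mu,$$
is an ordinary differential equation in $\mathcal B_{4\mu}$. Denote its solution on $J$ by $Y_G(t)h_0$.

Iterate Duhamel's formula, using $\|e^{tA}\|\le1$ for $t\ge0$. The term of degree $l$ in $G$ has norm at most $(C\theta^2)^l/l!$ and takes values in $\mathcal B_{\mu+l\theta}$. Since $\mu/\theta\ge\theta^3$, we obtain
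$$\|Y_G(t)h_0\|_0\le e^{C\theta^2}\|h_0\|_0,\qquad \|(1-\Pi_{2\mu})Y_G(t)h_0\|_0\le e^{-\theta}\|h_0\|_0.\tag{5.2}$$
The series also shows that $Y_G$ is holomorphic in $G$. The next lemma improves $\theta^2$ to $\theta$ for the translates of $K_\theta$.

**Lemma 5.2 (Complex translations).** *Let $\zeta_0=\pm i/\theta$ and $G_0=K_\theta^{\zeta_0e_j}$. Then*
$$\|Y_{G_0}(t)h_0\|_0\le e^{C\theta}\|h_0\|_0,\qquad t\in J,\quad h_0\in\mathcal B_\mu.\tag{5.3}$$

*Proof in case (S′).* Let $\|h_0\|_0=1$. Define
$$G(\zeta)=(K_j(\zeta))_\theta+G_0-(K_j(\zeta_0))_\theta .$$
This family is holomorphic, has width $\theta$, and satisfies $G(\zeta_0)=G_0$.

By (4.2) and the Cauchy estimates, both $G_0$ and $K_j(\zeta_0)$ are within $C\theta^{-n}$ of $\sum_{k<n}\zeta_0^kK^{(ke_j)}/k!$ in the norm $|\cdot|_q$. Together with (4.1), this gives
$$|G(\zeta)-K_j(\zeta)|_q\le C\theta^{-n},\qquad|\zeta|\le\rho.\tag{5.4}$$

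Let $\zeta$ be real and $h=Y_{G(\zeta)}h_0$. Then
$$(\partial_t-A-K_j(\zeta))h=(G(\zeta)-K_j(\zeta))\chi h-K_j(\zeta)(1-\chi)h .$$
By (5.4) and (5.2), the $H^q$ norm of the right side is at most $C\mu^{q+1}(\theta^{-n}\|h\|_0+e^{-\theta})$. So (E) gives
$$\sup_J\|h\|_0\le C\mu^q+C\mu^{-q-2}\sup_J\|h\|_0 .$$
Hence $\sup_J\|h\|_0\le C\mu^q\le e^\theta$.

The subharmonic function $\zeta\mapsto\log\|Y_{G(\zeta)}(t)h_0\|_0$ is therefore at most $\theta$ on the real diameter. By (5.2) it is at most $C\theta^2$ on the disc. By Lemma B.1, its value at $\zeta_0$ is at most $C\theta$. ∎

*Proof in case (H′).* Write $G_0=\sum b_l\partial_l+b_0$. The coefficients $b_l$ are bounded and Lipschitz in $(t,x)$, uniformly in $\mu$. Put $a(t,x,\xi)=\sum_{l\ge1}a_l\xi_l$, and define $b(t,x,\xi)$ likewise. By Lemma B.2, $a(t,x,\xi)$ has real eigenvalues.

We first locate the eigenvalues of $b$. For bounded $N\times N$ matrices $P,P'$, evaluating $\det(\lambda-P)$ at an eigenvalue $\lambda$ of $P'$ gives
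$$\operatorname{dist}(\lambda,\operatorname{spec}P)\le C|P-P'|^{1/N}.\tag{5.5}$$
Fix $t,x$ and $|\xi|=1$. Let
$$P(\zeta)=\sum_{k<n}\frac{\zeta^k}{k!}\partial_j^ka(t,x,\xi),\qquad \gamma(\zeta)=\max\{|\operatorname{Im}\lambda|:\lambda\in\operatorname{spec}P(\zeta)\}.$$
The function $\gamma$ is subharmonic, because it is the decreasing limit of $\max_\pm2^{-l}\log|e^{\pm i2^lP(\zeta)}|$. It is bounded on the unit disc. For real $\zeta$, $P(\zeta)$ is within $C|\zeta|^n$ of $a(t,x+\zeta e_j,\xi)$, so $\gamma(\zeta)\le C\zeta^2$ by (5.5). Lemma B.1 gives $\gamma(\zeta_0)\le C/\theta$. By Lemma 4.1, $|b-P(\zeta_0)|\le C\theta^{-n}$. Using (5.5) again and homogeneity,
$$|\operatorname{Im}\lambda|\le C|\xi|/\theta\qquad\text{for }\lambda\in\operatorname{spec}b(t,x,\xi).\tag{5.6}$$

Now freeze the coefficients. Take real functions $\phi_\nu$ with $\sum\phi_\nu^2=1$, supported in balls of centre $x_\nu$ and radius $C\mu^{-1/2}$, such that $x\mapsto(\phi_\nu(x))\in\ell^2$ has Lipschitz constant $C\mu^{1/2}$. Put $P_\nu=\sum_{l\ge1}b_l(t_0,x_\nu)\partial_l\chi$.

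Schur triangularization gives $|e^{tP}|\le C(1+t|P|)^{N-1}e^{t\max\operatorname{Re}\operatorname{spec}P}$ for every matrix $P$. So (5.6) implies
$$\|e^{tP_\nu}\|_{L^2\to L^2}\le\Gamma e^{Ct\mu/\theta}\quad(0\le t\le\tau),\qquad\Gamma=C\theta^{2N-2}.$$
For $h=Y_{G_0}h_0$ we have $\partial_t(\phi_\nu h)=P_\nu(\phi_\nu h)+r_\nu$, where
$$r_\nu=\sum_{l\ge1}\Big(\phi_\nu\big(b_l-b_l(t_0,x_\nu)\big)\partial_l\chi h+b_l(t_0,x_\nu)[\phi_\nu,\partial_l\chi]h\Big)+\phi_\nu b_0\chi h .$$
On the support of $\phi_\nu$ we have $|b_l-b_l(t_0,x_\nu)|\le C\mu^{-1/2}$, since $\tau\le\mu^{-1/2}$. The convolution kernel $k_l$ of $\partial_l\chi$ satisfies $\int|z||k_l(z)|\,dz\le C$. Hence
$$\Big(\sum_\nu\|r_\nu\|_0^2\Big)^{1/2}\le C\mu^{1/2}\|h\|_0 .$$
Duhamel's formula in $\ell^2(L^2)$ and Gronwall's lemma give
$$\|h(t)\|_0\le\Gamma\exp\big(C\mu\tau/\theta+C\Gamma\mu^{1/2}\tau\big)\|h_0\|_0 .$$
Here $\mu\tau/\theta=\theta$ and $\Gamma\mu^{1/2}\tau=C\theta^{2N}\mu^{-1/2}=C$. This proves (5.3). ∎

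**Approximate solutions with controlled spectrum.**

**Lemma 5.3 (One step).** *There is $C_1$ such that, for $\mu$ large, $\mu'=\mu(1+C_1\tau)$ and $h_0\in\mathcal B_\mu$, the function $\tilde h=\Pi_{\mu'}Y_{K_\theta}h_0$ satisfies*
$$\tilde h(t_0)=h_0,\qquad \sup_J\|L\tilde h\|_q\le\mu^{-q-1}\sup_J\|\tilde h\|_0 .$$

*Proof.* Let $h=Y_{K_\theta}h_0$. The identity $\mathcal T_zh=Y_{K_\theta^z}\mathcal T_zh_0$ holds for real $z$, and both sides are entire in $z$. For $z=\pm ie_j/\theta$, the operator $\mathcal T_z$ is the Fourier multiplier $e^{\mp\xi_j/\theta}$. Lemma 5.2 gives
$$\|e^{\pm D_j/\theta}h(t)\|_0\le e^{C\theta+\mu/\theta}\|h_0\|_0,\qquad j=1,\dots,d.$$
Therefore $\|(1-\Pi_\nu)h\|_0\le2d\,e^{C\theta-(\nu-\mu)/\theta}\|h_0\|_0$ for $\nu\ge\mu$.

Take $C_1=C+2$. Then $\mu'=\mu+C_1\theta^2\le2\mu$, and the tail $h^\sharp=(1-\Pi_{\mu'-\theta})h$ satisfies $\|h^\sharp\|_0\le e^{-\theta}\|h_0\|_0$. Since $K_\theta$ has width $\theta$,
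$$L\tilde h=\Pi_{\mu'}K_\theta\chi h-K\tilde h=(K_\theta-K)\tilde h-K_\theta\Pi_{\mu'}h^\sharp+\Pi_{\mu'}K_\theta\chi h^\sharp .$$
Its $H^q$ norm is at most $C\mu^{q+1}(\theta^{-n}\|\tilde h\|_0+e^{-\theta}\|h_0\|_0)$, and $\theta^{-n}=\mu^{-2q-3}$. ∎

**Lemma 5.4 (The whole time interval).** *There are $M_0$ and $C_2$ with the following property. For $M\ge M_0$ and $t_0\le t\le T$ there are linear maps $W_M(t,t_0):\mathcal B_M\to\mathcal B_{C_2M}$, Lipschitz in $t$, such that $W_M(t_0,t_0)h_0=h_0$ and*
$$\|W_Mh_0\|_p\le C\|h_0\|_{p+r},\qquad\|LW_Mh_0\|_0\le CM^{-1}\|h_0\|_0.\tag{5.7}$$

*Proof.* Apply Lemma 5.3 repeatedly, using the final value of each step as the datum of the next. With $\tau_i=\tau(\mu_i)$, this defines
$$\mu_0=M,\qquad \mu_{i+1}=\mu_i(1+C_1\tau_i),\qquad t_{i+1}=t_i+\tau_i .$$
We have $\mu_i\le Me^{C_1(t_i-t_0)}$. So time $T$ is reached in finitely many steps, and the spectrum stays in $Q_{C_2M}$ with $C_2=2e^{C_1T}$.

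The resulting function $h=W_Mh_0$ is continuous and piecewise $C^1$ in time. It satisfies $\|Lh\|_q\le M^{-q-1}\sup\|h\|_0$. Now apply (E) once, on all of $[t_0,T]$:
$$\sup\|h\|_p\le C\|h_0\|_{p+r}+CM^{-q-1}\sup\|h\|_0 .$$
For large $M$ the last term is absorbed, and both bounds follow. ∎

By construction $W_M$ is norm continuous in $(t,t_0)$. So is $\partial_tW_M$, outside finitely many lines on which $t-t_0$ is constant.

*Proof of Proposition 5.1.* Let $M$ run over $M_0,2M_0,4M_0,\dots$. Put $\Delta_{M_0}=\Pi_{M_0}$, and $\Delta_M=\Pi_M-\Pi_{M/2}$ for $M>M_0$. Define
$$W(t,t_0)=\sum_MW_M(t,t_0)\Delta_M,\qquad R(t,t_0)=LW(t,t_0).$$
Then $W(t_0,t_0)=I$. For $s>p$, the standard estimate for series with spectra in dyadic balls gives
$$\|Ww\|_s^2\le C_s\sum_MM^{2(s-p)}\|W_M\Delta_Mw\|_p^2\le C_s\|w\|^2_{s+r}.\tag{5.8}$$

To estimate $R$, let $h=W_Mh_0$ and $s\ge0$. By (5.7),
$$\|\Pi_{2C_2M}Lh\|_s\le C_sM^{s-1}\|h_0\|_0 .$$
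For $\nu\ge C_2M$, the width of $K_\nu$ gives $(1-\Pi_{2\nu})Lh=(1-\Pi_{2\nu})(K_\nu-K)h$. By (4.1) and (5.7), its $L^2$ norm is at most $C_l\nu^{-l}|K|_lM^{q+1}\|h_0\|_0$. Take $l=\lfloor s\rfloor+1$, sum over dyadic $\nu$, and then sum over $M$. We get
$$\|Rw\|_s\le C_s\big(\|w\|_s+|K|_{\lfloor s\rfloor+1}\|w\|_{q+2}\big).\tag{5.9}$$

Now correct the error by Levi's method. Let $\psi$ solve the Volterra equation
$$\psi(t)+\int_0^tR(t,t')\psi(t')\,dt'=f(t)-R(t,0)h_0 .$$
By (5.9) it has a unique solution, which belongs to $L^\infty H^s$ for every $s$. Since $|K|_{q+3}\le B$, Gronwall's lemma gives $\|\psi\|_{L^1H^{q+2}}\le C\|g\|_{q+2}$. A second application gives
$$\|\psi\|_{L^1H^s}\le C_s\big(\|g\|_s+|K|_{\lfloor s\rfloor+1}\|g\|_{q+2}\big).$$
The function
$$h(t)=W(t,0)h_0+\int_0^tW(t,t')\psi(t')\,dt'$$
is Lipschitz in time with values in every $H^s$. It satisfies $h(0)=h_0$ and $Lh=f$ almost everywhere, so $h\in\mathcal E^1$. Estimate (5.1) follows from (5.8), and uniqueness follows from (E). ∎

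## 6. Proof of Theorems 3.2 and 3.3

**Tame estimates.** Assume the hypothesis of Theorem 3.3. For some $k\ge\ell_0+1$ and $0<\varepsilon<\delta_0$, (E) holds for all $u\in\mathcal E$ with $\|u-u_*\|_{k,k}<\varepsilon$. By density it holds for all such $u\in\mathcal E^k$. Let
$$V=\{u\in\mathcal E^k:\ \|u-u_*\|_{k,k_1}<\varepsilon/2\},\qquad k_1=k+q+2n+\ell_0+d.$$
We claim that $K=\mathcal N'(u)$ satisfies the hypotheses of Proposition 5.1, uniformly for $u\in V$. In case (H), this follows from (4.3) and Sobolev embedding. In case (S), put
$$u_\zeta=\sum_{l<n}\frac{\zeta^l}{l!}\partial_j^lu,\qquad K_j(\zeta)=\mathcal N'(u_\zeta).$$
For a small $\rho$ independent of $u\in V$, we have $\|u_\zeta-u_*\|_{k,k}<\varepsilon$ when $|\zeta|\le\rho$. So (E) holds for real $\zeta$, and Lemma 4.2 gives holomorphy and the bound $B$. For real $\zeta$,
$$K^{\zeta e_j}=\mathcal N'(\mathcal T_{\zeta e_j}u),\qquad \mathcal T_{\zeta e_j}u-u_\zeta=O(\zeta^n).$$
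Hence $K_j$ has the required Taylor coefficients, and (S′) holds.

Theorem 3.3(i) now follows from (5.1) and (4.3).

**Local inversion.** The map $\Phi:V\to\mathcal E^{k-1}\times H^\infty$ is smooth tame. Using the linear equation to estimate $k$ time derivatives, we see that $\Phi'(u)$ has an inverse $\Psi(u)$ between these spaces, with tame estimates. The family $\Psi$ is continuous, by these estimates and the identity
$$\Psi(u)-\Psi(u')=\Psi(u)\big(\Phi'(u')-\Phi'(u)\big)\Psi(u').\tag{6.1}$$
By Theorem A.1, $\Phi$ has a smooth tame local inverse near $\Phi(u_*)$.

For $f\in\mathcal E$, the formula $u=v+\int_0^t(Au+\mathcal N(u)+f)\,dt'$ shows inductively that this inverse is smooth with values in every $\mathcal E^{k'}$. Thus $\Phi:\mathcal O\to\mathcal E\times H^\infty$ is a local diffeomorphism at $u_*$.

**Proof of Theorem 3.2.** *(i)⇒(ii).* Continuity at $(u_*,0,0)$ and linearity in the data give (4.5) uniformly near $u_*$. Apply Lemma 4.3.

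*(ii)⇒(iii) and (iv).* Let $u,u'\in U$ and $w=u'-u$. Then
$$L_uw=f'-f+\mathcal R,\qquad \mathcal R=\mathcal N(u')-\mathcal N(u)-\mathcal N'(u)w .$$
At each time,
$$\|\mathcal R\|_q\le C\|w\|_{q+\ell_0}^2\le C\|w\|_0\|w\|_{2q+2\ell_0}\le C\|w\|_0.\tag{6.2}$$
The first inequality follows from (4.3) at times when $\|w\|_{q+\ell_0}$ is small, and from the boundedness of $\mathcal R$ at the other times. The constant depends on $u,u'$, and it is uniform when both are near a given point.

Now (E) and Gronwall's lemma give the inequality in (iii) for every pair $u,u'\in U$, with a locally uniform constant. This proves (iii), and also injectivity and causality. Together with local inversion it proves (iv).

*(iii)⇒(ii).* Take $u'=u+\varepsilon h$, divide by $\varepsilon$, and let $\varepsilon\to0$.

*(iv)⇒(i).* The derivative of $\Phi^{-1}$ is a continuous family of inverses of $\Phi'(u)$. Existence on $[0,T']$ follows by extending the source. For uniqueness, extend a solution with zero data on $[0,T']$ to some $h\in\mathcal E$. By causality,
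$$\Phi^{-1}\big(\Phi(u)+\varepsilon\Phi'(u)h\big)=u\quad\text{on }[0,T'].$$
Differentiation at $\varepsilon=0$ gives $h=0$ there. ∎

**Proof of Theorem 3.3(ii).** For suitable $s_1,\delta$, the map $S(w)=\Phi^{-1}(f_*,v_*+w)$ is defined for smooth $w$ with $\|w\|_{s_1}\le\delta$, and satisfies tame estimates there. Combining these with (5.1), we find $\ell_1\ge1$ such that
$$\|S'(w)y\|_{0,s}\le C_s\big(\|y\|_{s+r}+\|w\|_{s+\ell_1}\|y\|_{q+2}\big),\qquad s\ge q+2 .$$
Increase $s_1$ so that $s_1\ge\ell_1+q+3$.

Let $s\ge s_1$, and let $w\in H^{s+r}$ with $\|w\|_{s_1}\le\delta$. Put $w_{-1}=0$ and, for $j\ge0$,
$$w_j=\Pi_{2^j}w,\qquad c_j=2^{j(s+r)}\|w_j-w_{j-1}\|_0,\qquad z_j=S(w_j)-S(w_{j-1}).$$
For $s'=s\pm1$, the $H^{s'+\ell_1}$ norm on the segment from $w_{j-1}$ to $w_j$ is at most $C2^{j(s'+\ell_1-s_1)}$. Integrating $S'$ along this segment gives
$$\|z_j\|_{0,s\pm1}\le C_s2^{\pm j}c_j .$$
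Hence $|\langle z_i(t),z_j(t)\rangle_{H^s}|\le C_s2^{-|i-j|}c_ic_j$. So $\sum z_j$ converges in $C([0,T];H^s)$, with norm at most $C_s\|c\|_{\ell^2}\le C_s\|w\|_{s+r}$. The function $u=u_*+\sum z_j=\lim S(w_j)$ is the required solution. ∎

## 7. Proof of Theorem 3.4

**Reduction of the linear problems to order one.** Write $\mathcal P'(u)=\partial_t^m-\sum a_{j\alpha}\partial_t^j\partial_x^\alpha$. Introduce the unknown $H=(h_{j\alpha})_{j+|\alpha|<m}$. For each $\alpha\ne0$ fix $i$ with $\alpha_i>0$. When $j+|\alpha|=m$ and $j<m$, let $h_{j\alpha}$ stand for $\partial_ih_{j,\alpha-e_i}$. Define a first order system $\mathbf L_uH=(f_{j\alpha})$ by
$$\partial_th_{j\alpha}-h_{j+1,\alpha}=f_{j\alpha}\quad(j\le m-2),\qquad \partial_th_{m-1,0}-\sum a_{j\alpha}h_{j\alpha}=f_{m-1,0}.$$

This system is well posed whenever $\mathcal P'(u)$ is. To see this, put $d_{j\alpha}=h_{j\alpha}-\partial_t^j\partial_x^\alpha h_{00}$. The first group of equations reads $\partial_td_{j\alpha}-d_{j+1,\alpha}=f_{j\alpha}$. Starting from $d_{00}=0$, it determines the $d_{j0}$ by increasing $j$. It then determines the other $d_{j\alpha}$ by decreasing $j$, from the initial values
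$$d_{j\alpha}(0)=h_{j\alpha}(0)-\partial_x^\alpha\big(h_{j0}(0)-d_{j0}(0)\big).$$
What remains is exactly a Cauchy problem for $\mathcal P'(u)h_{00}$ with known data.

In particular, if $H(0)=0$ and only the last source $f=f_{m-1,0}$ is nonzero, then all $d_{j\alpha}$ vanish and $\mathcal P'(u)h_{00}=f$.

**Uniformity.** Let $\mathcal Z\subset\mathcal E$ be the closed subspace of functions vanishing to infinite order at $t=0$. The equation determines the Taylor series of a formal solution. By Borel's lemma, the formal solutions form a nonempty translate of $\mathcal Z$, which is a complete metric space.

Let $\mathcal G_l$ be the set of formal solutions $u$ such that $\mathbf L_u$ satisfies (E) on $[0,T/l]$ with $p=0$ and $r=C_0=l$. Each $\mathcal G_l$ is closed. By the open mapping theorem and Lemma 4.3, applied to $\mathbf L_u$ on $[0,T_u]$, every formal solution lies in some $\mathcal G_l$.

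By Baire's theorem there are $l$, a formal solution $u_1$, an integer $k\ge m$ and $\varepsilon>0$ such that
$$u_1+w\in\mathcal G_l\qquad\text{for all }w\in\mathcal Z\text{ with }\|w\|_{k,k}<\varepsilon .$$
By (4.4), after decreasing $\varepsilon$ we may replace $T$ by $T/l$. We have no control over the choice of $u_1$, but any formal solution serves as a starting point.

**Existence.** The closure of $\mathcal Z$ in $\mathcal E^k$ is
$$\mathcal Z^k=\{w\in\mathcal E^k:\ \partial_t^jw(0)=0\text{ for }j\le k\}.$$
By density, $\mathbf L_{u_1+w}$ satisfies (E) uniformly for $w$ near $0$ in $\mathcal Z^k$. On a smaller neighbourhood it also satisfies (H′) uniformly.

The map $w\mapsto\mathcal P(u_1+w)$ is smooth tame from $\mathcal Z^k$ to $\mathcal Z^{k-m}$. Given $f\in\mathcal Z^{k-m}$, Proposition 5.1 solves $\mathcal P'(u_1+w)h=f$ uniquely with zero Cauchy data. The equation shows that $h\in\mathcal Z^k$ and gives tame bounds for its time derivatives. Continuity of the inverses follows from (6.1). By Theorem A.1, the image of the map contains a neighbourhood of $f_1=\mathcal P(u_1)$.

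Let $\beta$ be smooth, equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. Since $f_1$ vanishes to infinite order at $0$, we have $\beta(t/\eta)f_1\to f_1$ in $\mathcal E$ as $\eta\to0$. For small $\eta$ there is therefore $w\in\mathcal Z^k$ with $\mathcal P(u_1+w)=\beta(t/\eta)f_1$. Then $u=u_1+w$ solves (3.1) on $[0,\eta]$. It is smooth in time by the equation.

**Uniqueness.** A solution $u$ extends to a formal solution, so $\mathbf L_u$ satisfies (E) near $t=0$. Let $u'$ be another solution, and let $H$ collect the derivatives of $u'-u$ of order less than $m$. Then $H(0)=0$, and $\|\mathbf L_uH\|_q\le C\|H\|_0$ as in (6.2). By (E) and Gronwall's lemma, $H=0$ near $t=0$. ∎

## 8. Proof of Theorem 3.5

**The coefficients.** For each $j\ge1$, divide $[\frac1{j+1},\frac1j)$ into consecutive intervals $I_{j,n}$, $n\ge0$. Their lengths, and associated parameters, are
$$|I_{j,n}|=\frac1{j(j+1)(n+1)(n+2)},\qquad\varepsilon_{j,n}=e^{-j-n}.$$
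On $I_{j,n}$ take rescaled copies $\beta_1,\beta_2,\beta_3$ of a fixed nonnegative bump function, supported in the three successive thirds, each with integral $\varepsilon=\varepsilon_{j,n}$. For even $n$ put
$$a=\beta_1(t)(1-e^{-ix})+\beta_3(t)(1-e^{ix}),\qquad b=0,\qquad c=\beta_2(t).$$
For odd $n$ exchange $(a,x)$ with $(b,y)$. The coefficients are smooth, because $\sum\varepsilon_{j,n}|I_{j,n}|^{-k}<\infty$ for all $k$. We write the formulas below for even $n$.

Let $e_{\xi,\eta}=e^{i(\xi x+\eta y)}$. The flows across the first and last thirds are $\Theta_-$ and $\Theta_+$, where
$$\Theta_\pm e_{\xi,\eta}=\exp\big(\varepsilon\eta^2(e^{\pm ix}-1)\big)e_{\xi,\eta}=\mathbb E\,e_{\xi\pm P,\eta},\tag{8.1}$$
and $P$ is a Poisson random variable with mean $\varepsilon\eta^2$. We use the algebra norms
$$[h]_s=\sum(1+|\xi|+|\eta|)^s|\hat h(\xi,\eta)| .$$

**The linearized problems.** Since $\operatorname{Re}\langle a(t,x)\partial_y^2h,h\rangle\le0$, and similarly for $b$, the energy method gives (E) with $p=r=0$, locally uniformly in $u$. This implies uniqueness.

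Across a whole interval $I_{j,n}$, the linearized flow is
$$h\mapsto\Theta_+(\kappa\,\Theta_-h),\qquad \kappa=\exp\Big(2\int\beta_2u\,dt\Big),\qquad[\kappa-1]_s\le C_s\varepsilon .$$
All constants here are locally uniform in $u$. By (8.1),
$$\Theta_+(e_{k,l}\,\Theta_-e_{\xi,\eta})=\mathbb E\,e_{\xi+k+P'-P,\ \eta+l},$$
where $P,P'$ are independent Poisson variables with means $\varepsilon\eta^2$ and $\varepsilon(\eta+l)^2$.

Let $s\ge2$ be even. The central moment of order $s$ of a Poisson variable with mean $\lambda$ is at most $C_s(\lambda+\lambda^{s/2})$. Therefore
$$\|P'-P\|_{L^s}\le|l|(2|\eta|+|l|)+C_s\varepsilon^{1/s}(1+|\eta|+|l|).$$
Minkowski's inequality gives
$$[\Theta_+\Theta_-h]_s\le(1+C_s\varepsilon^{1/s})[h]_s,\qquad[\Theta_+(e_{k,l}\Theta_-h)]_s\le C_s(1+|k|+|l|)^{2s}[h]_s .$$
So the flow across $I_{j,n}$ has norm at most $1+C_s\varepsilon_{j,n}^{1/s}$, and the product of these numbers converges.

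We also have $[\Theta_\pm h]_s\le C_s[h]_{2s}$, uniformly for $0\le\varepsilon\le1$. Thus the flow across part of an interval is bounded from $[\cdot]_{4s}$ to $[\cdot]_s$.

Keep the coefficients on finitely many intervals only. The resulting propagator satisfies
$$[h(t)]_s\le C_s[h(t_0)]_{16s},$$
independently of the intervals kept. Duhamel's formula and Ascoli's theorem give smooth solutions of the full linearized problem, with the corresponding bounds. Continuity follows from (6.1). This proves (i).

**The nonlinear problem.** Suppose that $u$ is a smooth solution on $[0,T']$ with $u(0)=\delta e^{iy}$.

By (8.1) and the same limit, the flow of the linear part of (3.2) is a contraction for $[\cdot]_0$ and preserves nonnegativity of Fourier coefficients. Picard iteration in $[\cdot]_0$, on successive short intervals, shows that $\hat u\ge0$. Consequently
$$\partial_t\hat u(0,1)\ge-C\hat u(0,1),\qquad\partial_t\hat u(0,l+1)\ge-C_l\,\hat u(0,l+1)+c\,\hat u(0,1)\hat u(0,l).$$
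The function $c$ does not vanish identically near $0$. By induction, $\hat u(t;0,l)>0$ for all $t>0$ and $l\ge1$.

Fix $j$ with $1/j\le T'$. Let $t_n$ be the left end of $I_{j,n}$, and write $\varepsilon_n=\varepsilon_{j,n}$. Define $\nu_n$ by $\varepsilon_n\nu_n=e\cdot2^{2^n}$. Then
$$\nu_{n+1}=\varepsilon_n\nu_n^2,\qquad \varepsilon_n\nu_n\ge4 .$$
Let $m_n$ be the sum of the Fourier coefficients of $u(t_n)$ over $\{\xi\ge0,\ \eta\ge\nu_n\}$ if $n$ is even, and over $\{\eta\ge0,\ \xi\ge\nu_n\}$ if $n$ is odd. We have shown that $m_0>0$.

On the middle third of $I_{j,n}$ the equation is $\partial_tu=\beta_2u^2$. Hence the coefficients of $u(t_{n+1})$ dominate those of
$$\varepsilon_n\Theta_+\big((\Theta_-u(t_n))^2\big)=\varepsilon_n\sum\hat u(t_n;\xi_1,\eta_1)\,\hat u(t_n;\xi_2,\eta_2)\,\mathbb E\,e_{\xi_1+\xi_2+Z,\ \eta_1+\eta_2}.$$
Here $Z=P'-P_1-P_2$, with independent Poisson variables of means $\varepsilon_n(\eta_1+\eta_2)^2$, $\varepsilon_n\eta_1^2$ and $\varepsilon_n\eta_2^2$.

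Let $\eta_1,\eta_2\ge\nu_n$. Then $Z$ has mean $2\varepsilon_n\eta_1\eta_2$ and variance at most $2(\eta_1+\eta_2)^2$. By Chebyshev's inequality, with probability at least $1/2$,
$$Z\ge2\varepsilon_n\eta_1\eta_2-2(\eta_1+\eta_2)\ge(2\varepsilon_n-4/\nu_n)\eta_1\eta_2\ge\nu_{n+1}.$$
Thus $m_{n+1}\ge\frac12\varepsilon_nm_n^2$. The numbers $z_n=\varepsilon_nm_n/(2e)$ therefore satisfy $z_{n+1}\ge z_n^2$, and
$$[u(t_n)]_s\ge m_n\nu_n^s\ge(2^sz_0)^{2^n}.$$
If $2^sz_0>1$, this is unbounded as $n\to\infty$. That contradicts the smoothness of $u$ on $[0,T']\times\mathbb T^2$. ∎

## Appendix A. The Nash–Moser theorem

We use the terminology of [Ha]. A continuous map between graded Fréchet spaces is *tame* if, near each point, $\|\Phi(u)\|_s\le C_s(1+\|u\|_{s+\ell})$ for some $\ell$ and all large $s$. It is *smooth tame* if it is smooth and all its derivatives are tame. A *tame space* is a tame direct summand of a space of exponentially decreasing sequences in a Banach space. The spaces $H^\infty$, $\mathcal E^k$ and $\mathcal Z^k$ are tame, by Littlewood–Paley decomposition in $x$.

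**Theorem A.1** ([Ha, Theorems II.3.1.1 and III.1.1.1]). *Let $\Phi$ be a smooth tame map from an open subset $V$ of a tame space into a tame space. Suppose that $\Phi'(u)$ is bijective for all $u\in V$, and that $(u,g)\mapsto\Phi'(u)^{-1}g$ is continuous and tame. Then $\Phi$ is locally invertible, and its local inverses are smooth tame.*

## Appendix B. Two auxiliary lemmas

**Lemma B.1.** *Let $\gamma$ be subharmonic near the disc $|\zeta|\le\rho$, and let $b\ge0$. Suppose that $\gamma\le a+b$ on the disc and $\gamma(\zeta)\le a+b\zeta^2/\rho^2$ on its real diameter. Then $\gamma(iy)\le a+3b|y|/\rho$ for $|y|\le\rho$.*

*Proof.* Rescale to $\rho=1$. The function $a+b(\operatorname{Re}\zeta^2+3|\operatorname{Im}\zeta|)$ is harmonic in each half disc. It dominates $\gamma$ on the diameter. It also does so on the circle, since $1-2y^2+3|y|\ge1$ for $|y|\le1$. Apply the maximum principle. ∎

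The next lemma is a form of the Lax–Mizohata theorem; see [IP]. We prove the version used above.

**Lemma B.2.** *Under (H′) and (E), the matrix $a(t,x,\xi)=\sum_{l\ge1}a_l(t,x)\xi_l$ has real eigenvalues for all $t,x$ and all real $\xi$.*

*Proof.* Suppose not. By continuity and homogeneity, there are $t_0<T$, $x_0$ and $\xi_0\in\mathbb Z^d$ such that $P_0=ia(t_0,x_0,\xi_0)$ has an eigenvalue with positive real part. Let $\lambda$ be one with maximal real part $\gamma$, and let $\omega$ be a corresponding eigenvector.

For a large integer $M$, put $\varepsilon=M^{-1/2}$ and
$$h(t,x)=e^{iM\xi_0\cdot x}w(s,z),\qquad s=M(t-t_0),\qquad z=(x-x_0)/\varepsilon .$$
Then $Lh=Me^{iM\xi_0\cdot x}(\partial_s-P_0-\varepsilon R)w$. Here $R$ is a first order operator in $z$. Its coefficients and their $z$-derivatives are bounded uniformly in $M$ for $|z|\le1$ and $0\le s\le M^{1/2}$.

Take $\phi\ne0$ smooth and supported in the unit ball, and define
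$$w_0=e^{\lambda s}\phi(z)\omega,\qquad w_{l+1}=\int_0^se^{(s-s')P_0}Rw_l\,ds',\qquad w=\sum_{l<2q+6}\varepsilon^lw_l .$$
By induction, $\|w_l(s)\|_{H^k}\le C_{k,l}(1+s)^{lN}e^{\gamma s}$. Moreover $(\partial_s-P_0-\varepsilon R)w=-\varepsilon^{2q+6}Rw_{2q+5}$.

At $s=\gamma^{-1}(q+1)\log M$ we have $\|h\|_0\ge c\,\varepsilon^{d/2}M^{q+1}$. On the other hand, $\|h(t_0)\|_q$, and $\|Lh\|_q$ up to that time, are at most $C\varepsilon^{d/2}M^q$. This contradicts (E) as $M\to\infty$. ∎

## References

[AL] B. Alvarez-Samaniego, D. Lannes, *A Nash–Moser theorem for singular evolution equations. Application to the Serre and Green–Naghdi equations*, Indiana Univ. Math. J. 57 (2008).

[BH1] P. Baldi, E. Haus, *A Nash–Moser–Hörmander implicit function theorem with applications to control and Cauchy problems for PDEs*, J. Funct. Anal. 273 (2017).

[BH2] P. Baldi, E. Haus, *Size of data in implicit function problems and singular perturbations for nonlinear Schrödinger systems*, arXiv preprint (2019).

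[Br] M. D. Bronshtein, *The Cauchy problem for hyperbolic operators with characteristics of variable multiplicity*, Trudy Moskov. Mat. Obshch. 41 (1980).

[CNR] F. Colombini, T. Nishitani, J. Rauch, *Weakly hyperbolic systems by symmetrization*, arXiv:1508.03945.

[CS] F. Colombini, S. Spagnolo, *An example of a weakly hyperbolic Cauchy problem not well posed in $C^\infty$*, Acta Math. 148 (1982).

[DD] P. D'Ancona, M. Di Flaviano, *On quasilinear hyperbolic equations with degenerate principal part*, Tsukuba J. Math. 22 (1998).

[EM] D. Ebin, J. Marsden, *Groups of diffeomorphisms and the motion of an incompressible fluid*, Ann. of Math. 92 (1970).

[ES] I. Ekeland, É. Séré, *A surjection theorem for maps with singular perturbation and loss of derivatives*, J. Eur. Math. Soc. 23 (2021).

[Ha] R. S. Hamilton, *The inverse function theorem of Nash and Moser*, Bull. Amer. Math. Soc. 7 (1982).

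[Hö] L. Hörmander, *The boundary problems of physical geodesy*, Arch. Rational Mech. Anal. 62 (1976).

[IP] V. Ya. Ivrii, V. M. Petkov, *Necessary conditions for the Cauchy problem for non-strictly hyperbolic equations to be well-posed*, Russian Math. Surveys 29 (1974).

[IT] M. Ifrim, D. Tataru, *Local well-posedness for quasi-linear problems: a primer*, Bull. Amer. Math. Soc. 60 (2023).

[Iw] N. Iwasaki, *Nonlinear effectively hyperbolic equations*, Séminaire Équations aux dérivées partielles (Polytechnique), 1985–1986, exp. 12.

[KL] H.-O. Kreiss, J. Lorenz, *Initial-Boundary Value Problems and the Navier–Stokes Equations*, Academic Press, 1989.

[La] D. Lannes, *Well-posedness of the water-waves equations*, J. Amer. Math. Soc. 18 (2005).

[LZ] S. Łojasiewicz Jr., E. Zehnder, *An inverse function theorem in Fréchet-spaces*, J. Funct. Anal. 33 (1979).

[Me] G. Métivier, *Remarks on the well-posedness of the nonlinear Cauchy problem*, Contemp. Math. 368 (2005).

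[MR] G. Métivier, J. Rauch, *Dispersive stabilization*, Bull. London Math. Soc. 42 (2010).

[TZ] B. Texier, K. Zumbrun, *Nash–Moser iteration and singular perturbations*, Ann. Inst. H. Poincaré Anal. Non Linéaire 28 (2011).

[W1] S. Wakabayashi, *Analytic singularities of solutions of the hyperbolic Cauchy problem*, Proc. Japan Acad. Ser. A 59 (1983).

[W2] S. Wakabayashi, *The Lax–Mizohata theorem for nonlinear Cauchy problems*, Comm. Partial Differential Equations 26 (2001).
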